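\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\G}{{\mathfrak g}}
\newcommand{\HH}{{\mathfrak h}}
\newcommand{\SL}{{\mathfrak{sl}}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title[KZB equations and mapping class groups]
{Knizhnik--Zamolodchikov--Bernard equations and mapping class groups of genus one}
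\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the monodromy of a single system of
Knizhnik--Zamolodchikov--Bernard equations, of rank $n(n+1)$, is a faithful
projective representation of the pure mapping class group of the torus with
$n$ marked points. The system is attached to $\SL_3$ (or to any simple Lie
algebra not of type $A_1$, $B_2$ or $G_2$), to explicit Verma modules, and to
any $\kappa$ such that $e^{2\pi i/\kappa}$ is transcendental. This is an
elliptic counterpart of the faithfulness theorem of S. Bigelow and D. Krammer.
We deduce it from a formula of Paley--Wiener type, which expresses the growth
of a hypergeometric solution through the convex hull of its contour, once the
contour has been pulled tight. The formula also shows that the monodromy
computes rotation sets of pseudo-Anosov maps.
\end{abstract}

\maketitle

\subsection*{Introduction}

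Our purpose is to show that the Knizhnik--Zamolodchikov--Bernard (KZB)
equations can detect every mapping class of a marked torus. These equations
(\cite{Be,FW}) are built from the elliptic dynamical $r$-matrix, whose
quantization was related to quasi-Hopf algebras by B. Enriquez and G. Felder
(\cite{EF}). Their monodromy was expressed in terms of Drinfeld's associator
by D. Calaque, B. Enriquez and P. Etingof (\cite{CEE}). We are concerned with
its kernel.

In genus zero, S. Bigelow (\cite{Bi}) and D. Krammer (\cite{Kr}) proved that
the representation of the braid group constructed by R. Lawrence (\cite{La})
from pairs of points is faithful. This representation is the monodromy of the
Knizhnik--Zamolodchikov equations with two integration variables and generic
parameters (see \cite{Ko}). So one system of finite rank suffices to
distinguish all braids.

Less is known in positive genus. At positive integer levels, Dehn twists act
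on conformal blocks with finite order. The theorems of J. Andersen
(\cite{An}) and of M. Freedman, K. Walker and Z. Wang (\cite{FWW}) give
faithfulness only when infinitely many levels are used together. Homological
representations for the torus were introduced by M. Crivelli, G. Felder and
C. Wieczerkowski (\cite{CFW}). Related ones for all surfaces are due to
B. H. An and K. H. Ko (\cite{AK}) and to C. Blanchet, M. Palmer and A. Shaukat
(\cite{BPS}), who leave their faithfulness open; see also \cite{DM}. We know
of no published faithfulness result for a fixed KZB system with an arbitrary
number of points.

Our main result (Thm.~\ref{faithful}) is the following. Let $\beta$ be the
highest root of $\SL_3$, let $n\ge2$, and consider the KZB equations on the
zero weight space of the tensor product of $n$ Verma modules of highest weight
$\beta/n$. {\em If $e^{2\pi i/\kappa}$ is transcendental, for instance if
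$\kappa=\sqrt2$, then no nontrivial element of the pure mapping class group
$\Gamma_{1,n}$ acts on the solutions as a scalar.} The statement in the text
allows other Lie algebras and other weights.

To prove it, we use the integral solutions of G. Felder and A. Varchenko
(\cite{FV}), which we recall in section \ref{equations}. An arc $T$ between
two marked points, lifted to $\CC$, defines a double integral $J_T(\xi)$, which
is an entire function of a spectral parameter $\xi$. Let us pull $T$ tight
around the lifts of the marked points, and call $K(T)$ the convex hull of the
result. We show (Thm.~\ref{growth}) that
$$
\lim_{s\to+\infty}\frac1s\log\|J_T(s\xi)\|=2\max_{t\in K(T)}\Ree(\xi t),
$$
provided the maximum is reached at a single point, which is not an end of $T$.
The inequality $\le$ is easy. The point is that $T$ may pass many times around
a vertex of $K(T)$, in both directions, and that the contributions of these
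passages never cancel.

There are two reasons for this. The first is proper to the torus: near a
vertex of $K(T)$, one integration variable does not wind around the lattice
translates of the other (section \ref{taut}). The argument is of the kind used
for minimal geodesics in Aubry--Mather theory. It reduces the leading
coefficient to a sum attached to an arc in the plane. The second is a
positivity property of this sum (section \ref{sum}). Here we follow Bigelow's
proof of his Key Lemma (\cite{Bi}). His argument uses two independent
parameters, whereas we only have $\kappa$, so we must also follow the direction
of the tangent. The two labels which we attach to a passage are close to those
of T. Ito and B. Wiest (\cite{IW}).

Faithfulness then follows quickly (section \ref{monodromy}), because a mapping
class which bends a straight arc changes the growth of the corresponding
solution. In section \ref{rotation} we iterate the monodromy of a
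pseudo-Anosov class, and obtain its rotation set in the limit
(Thm.~\ref{rot}).

We end with what is not proved here. The case of $\SL_2$, which is the one
studied in \cite{EF,CFW}, is not covered, because a sign needed in section
\ref{sum} is reversed there (Remark \ref{sl2}). Finite-dimensional modules are
not covered either. Since the solutions depend on the dynamical variable, they
form an infinite-dimensional space. So we do not obtain the linearity of
$\Gamma_{1,n}$, which is known for $n\le3$ (see \cite{So}).

\section{The KZB equations and their hypergeometric solutions}
\label{equations}

\subsection{The equations}

Let $\Imm\tau>0$, $L=\ZZ+\tau\ZZ$ and $E=\CC/L$. We denote by $\theta$ the odd
Jacobi theta function of $L$, normalized by $\theta'(0)=1$, and we set
$$
\sigma_x(u)=\frac{\theta(x-u)}{\theta(x)\theta(u)}.
$$
As a function of $u$, this is $1$-periodic and is multiplied by $e^{2\pi ix}$
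under $u\mapsto u+\tau$. Its poles are simple and lie on $L$, and its residue
at $0$ is $1$. Comparing multipliers and residues in $u_1$, we get
\begin{equation}\label{fay}
\sigma_x(u_1-u_2)\sigma_{x+y}(u_2)+\sigma_y(u_2-u_1)\sigma_{x+y}(u_1)
=\sigma_x(u_1)\sigma_y(u_2).
\end{equation}

Let $\G$ be a complex simple Lie algebra with Cartan subalgebra $\HH$. We
assume that it has two adjacent simple roots $\al_1,\al_2$ of the same length;
this excludes only the types $A_1$, $B_2$ and $G_2$. We normalize the invariant
form by $(\al_1,\al_1)=2$, and set $\beta=\al_1+\al_2$. Thus
$$
(\al_1,\al_2)=-1,\qquad(\al_1,\beta)=(\al_2,\beta)=1 .
$$
Fix $n\ge2$ and positive rational numbers $c_1,\dots,c_n$ with sum $1$. Let
$V$ be the tensor product of the Verma modules of highest weights
$\La_j=c_j\beta$, and let $\mathbf v$ be the product of their highest weight
vectors. Let $f_1,f_2$ be the Chevalley generators of weights $-\al_1,-\al_2$.
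The zero weight space $V[0]$ has dimension $n(n+1)$. It has the basis
$$
f_1^{(j)}f_2^{(l)}\mathbf v\quad(j\ne l),\qquad
(f_1f_2)^{(j)}\mathbf v,\qquad(f_2f_1)^{(j)}\mathbf v,
$$
where an upper index indicates a tensor factor.

Choose an orthonormal basis $(h_\nu)$ of $\HH$, and root vectors with
$(e_\al,e_{-\al})=1$. The elliptic dynamical $r$-matrix is
$$
r(u,\la)=\frac{\theta'}{\theta}(u)\sum_\nu h_\nu\otimes h_\nu
+\sum_\al\sigma_{\al(\la)}(u)\,e_\al\otimes e_{-\al},\qquad\la\in\HH .
$$
The KZB system for a function $\psi(z,\tau,\la)$ with values in $V[0]$ consists
of the equations
\begin{equation}\label{KZB}
\kappa\frac{\partial\psi}{\partial z_j}
=-\sum_\nu h_\nu^{(j)}\frac{\partial\psi}{\partial\la_\nu}
+\sum_{l\ne j}r^{(jl)}(z_j-z_l,\la)\psi,\qquad j=1,\dots,n,
\end{equation}
and of a compatible heat equation for $\partial\psi/\partial\tau$. The latter
is written in \cite{FW,FV}; we will not need its form.

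Throughout the paper we set
$$
\ve=-1/\kappa,\qquad p^x=e^{\pi i\ve x},
$$
and {\em we assume that $e^{2\pi i/\kappa}$ is transcendental}. In particular
$\ve$ is not rational. By the Gelfond--Schneider theorem, the assumption holds
for every irrational algebraic $\kappa$.

\subsection{Monodromy}

Let $\cZ$ be the set of $z\in\CC^n$ such that $z_j-z_l\notin L$ for $j\ne l$.
Let $\cS$ be the space of solutions of the KZB system which are meromorphic in
$\la$, and holomorphic on the universal cover of the space of pairs $(z,\tau)$.
Let $\Gamma_{1,n}$ be the group of isotopy classes of orientation preserving
homeomorphisms of $E$ which fix each of the marked points $z_j\bmod L$.

The system is invariant under the translations of the $z_j$ by $L$ and under
$SL_2(\ZZ)$, if these are accompanied by explicit changes of $\psi$ and $\la$.
Therefore $\Gamma_{1,n}$ acts projectively on $\cS$ (see \cite{FW,CEE}). We use
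only the existence of this action, and its restriction to the following
subgroup.

For $z\in\cZ$, set $Z=\bigcup_j(z_j+L)$. Let $\Gamma^0$ be the normal subgroup
of $\Gamma_{1,n}$ formed by the classes which have a lift to $\CC$ fixing $Z$
pointwise. The Birman exact sequence identifies $\Gamma^0$ with $\pi_1(\cZ)$.
This group acts on $\cS$ by analytic continuation in $z$.

\subsection{Solutions attached to arcs}

Let us set
$$
\Theta^\ve=\theta(t_2-t_1)^{\ve}\prod_{a=1}^2\prod_{j=1}^n
\theta(t_a-z_j)^{\ve c_j}
$$
and, with $\la_a=\al_a(\la)$ for $a=1,2$,
\begin{align*}
\omega={}&\sum_{j\ne l}\sigma_{\la_1}(t_1-z_j)\sigma_{\la_2}(t_2-z_l)
f_1^{(j)}f_2^{(l)}\mathbf v\\
&+\sum_j\sigma_{\la_1}(t_1-t_2)\sigma_{\la_1+\la_2}(t_2-z_j)
(f_1f_2)^{(j)}\mathbf v\\
&+\sum_j\sigma_{\la_2}(t_2-t_1)\sigma_{\la_1+\la_2}(t_1-z_j)
(f_2f_1)^{(j)}\mathbf v .
\end{align*}

\begin{defin}
A contour is a smooth embedding $T:[0,1]\to\CC$ whose projection to $E$ is
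injective, and which meets $Z$ exactly at its two ends. Two contours are
isotopic if they are connected by a family of contours.
\end{defin}

So a contour is a lift of a simple arc joining two distinct marked points. We
also write $T$ for its image. For $\xi\in\CC$, we set
\begin{equation}\label{J}
J_T(\xi)=\int_{0<s_1<s_2<1}e^{\xi(t_1+t_2)}\,\Theta^\ve\,\omega\;dt_1dt_2,
\qquad t_a=T(s_a).
\end{equation}
This involves a choice of branch of $\Theta^\ve$ on the triangle. Another
choice multiplies $J_T$ by a nonzero constant.

The integral converges for $\Ree\ve>0$. By Stokes' formula, it depends only on
the isotopy class of $T$. Each component of the integrand is a smooth function
on the closed triangle, multiplied by powers of $s_1$, $s_2$, $s_2-s_1$,
$1-s_1$ and $1-s_2$. The exponents are positive rational multiples of $\ve$, up
to integers. In polar coordinates at the corners $(0,0)$ and $(1,1)$, the
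singular factors become products of the distributions $x_+^a$ of \cite{GS}.
They therefore continue meromorphically in $\ve$, as distributions of finite
order, with poles only at rational points. This defines $J_T$ for our value of
$\ve$. It also gives the estimate
\begin{equation}\label{upper}
H_T(\xi):=\limsup_{s\to+\infty}\frac1s\log\|J_T(s\xi)\|
\le2\max_{t\in T}\Ree(\xi t).
\end{equation}
Here and in all asymptotic statements, $z$, $\tau$ and $\la$ are fixed, with
$\al(\la)\notin L$ for all roots $\al$.

\begin{prop}[see \cite{FV}]\label{FVprop}
Let $\mu=\kappa\xi\beta/(2\pi i)$, and let $T$ vary continuously with
$(z,\tau)$. Then
$$
\psi_{T,\xi}=e^{\pi i(\mu,\mu)\tau/\kappa+2\pi i\mu(\la)
-2\pi i\sum_j(\mu,\La_j)z_j/\kappa}
\prod_{j<l}\theta(z_j-z_l)^{(\La_j,\La_l)/\kappa}\;J_T(\xi)
$$
belongs to $\cS$, up to a nonvanishing factor which depends only on $\tau$ and
on the normalization of the heat equation.
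\end{prop}

This is the case of two integration variables of the integral formula of
\cite{FV}, which says that the KZB operators send the integrand to exact forms.
For $\Ree\ve$ large there are no boundary terms on our triangle. The other
values of $\ve$ follow by analytic continuation.

When $z$ follows a loop $\phi\in\pi_1(\cZ)=\Gamma^0$, the contour $T$ is
carried to its image $\phi(T)$ under the lift of $\phi$ which fixes $Z$. The
factor in front of $J_T$ is multiplied by a constant. Hence
\begin{equation}\label{cont}
\phi\cdot\psi_{T,\xi}=C\,\psi_{\phi(T),\xi},
\end{equation}
where $C\ne0$ does not depend on $\xi$.

\section{Taut contours}\label{taut}

\subsection{The polygon $K(T)$}

We recall some standard facts on flat surfaces with punctures (see \cite{MT},
sect.~2). Let $X$ be the metric completion of the universal cover of $\CC-Z$,
for the Euclidean metric. It is a CAT(0) space, and the added points are cone
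points of infinite angle. A contour $T$ lifts to a path between two cone
points. The geodesic between these points consists of finitely many straight
segments, and consecutive segments meet at a cone point with an angle at least
$\pi$. We call the projection of this geodesic to $\CC$ the {\em taut path} of
$T$.

The taut path may run several times along the same segment. It is a limit of
contours isotopic to $T$, which follow its segments, and turn around its
interior vertices along small arcs.

\begin{defin}
$K(T)$ is the convex hull of the taut path of $T$. For $\xi\in\CC$, we set
$h_T(\xi)=\max_{t\in K(T)}\Ree(\xi t)$.
\end{defin}

The vertices of $K(T)$ belong to $Z$. Applying (\ref{upper}) to contours which
approach the taut path, we obtain
\begin{equation}\label{upper2}
H_T(\xi)\le2h_T(\xi).
\end{equation}

\subsection{Position near a vertex}\label{position}

Until the end of section \ref{asymptotics}, we fix $T$ and $\xi$ with
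$|\xi|=1$. We assume that $\Ree(\xi t)$ reaches its maximum on $K=K(T)$ at a
single point $w$, which is not an end of $T$. We use the coordinate
$v=\xi(t-w)$.

Let $B$ be the disc $|v|\le R$. We choose $R$ small enough for the following
to hold: $B$ contains no point of $Z$ other than $w$; it meets only those
segments of the taut path which end at $w$; the nonzero elements of $L$ have
modulus $>2R$; and the points of $Z-K$ are at distance $>3R$ from $K$.

Call {\em hairpin} a smooth simple arc in $B-\{w\}$ of the following shape. It
enters along a radius contained in $\{\Ree v<0\}$, turns around $w$, and leaves
along another such radius. It meets the half-line $v>0$ once, at a right angle.

\begin{lemma}\label{normal}
After an isotopy of $T$, there is $\delta>0$ such that:

1) $T$ lies within distance $R$ of $K$, and $T\cap B$ consists of $m\ge1$
disjoint hairpins, which are radial for $|v|\ge R/4$;

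2) $\Ree v\le\delta/2$ on $T$, and $\Ree v\le-\delta$ on the part of $T$ where
$|v|\ge R/2$;

3) a subarc of $T$ joining two distinct hairpins, closed by a path in
$B-\{w\}$, is never contractible in $\CC-Z$.
\end{lemma}

\begin{proof}
The taut path lies in $\{\Ree v<0\}$ except at $w$. So $\Ree v\le-2\delta$ on
its part where $|v|\ge R/2$, for some $\delta>0$. Let $m$ be the number of its
passages through $w$. Take for $T$ a contour close to the taut path. After a
small isotopy supported near $B+L$, we may assume that it is radial in $B$
outside a very small disc around $w$.

At each passage, both segments lie in the open half-plane $\Ree v<0$, and the
angle swept around $w$ is at least $\pi$. So the passage goes across the
half-line $v>0$. Being simple and disjoint, the $m$ passages can be made into
hairpins by an isotopy of the small disc, repeated in its translates by $L$.
This gives 1) and 2).

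A geodesic of $X$ visits each cone point at most once. So, on a lift of $T$,
distinct hairpins turn around distinct cone points. This gives 3).
\end{proof}

We now keep $T$ in this position, and number the hairpins in their order along
$T$. Let $x_k>0$ be the point where the $k$th hairpin meets the half-line
$v>0$. Let $e_k=1$ if it turns counterclockwise, and $e_k=-1$ otherwise. Let
$\ell_{kl}$ be the loop which goes from $x_k$ to $x_l$ along $T$, and returns
along the half-line. For $y\in z_j+L$, put $c(y)=c_j$. We define rational
numbers $a_k$ by $a_1=0$ and
\begin{equation}\label{ak}
a_l-a_k=\sum_{y\in Z}c(y)\wind(\ell_{kl},y).
\end{equation}

Choose a continuous determination of $\arg(v_2-v_1)$ on the triangle of pairs
of points of $T$ such that $v_1$ precedes $v_2$. On the diagonal, it extends as
the direction of the tangent. Let $\pi\vt_{kl}$ be its value at $(x_k,x_l)$ for
$k<l$, and let $\pi\vt_k$ be its value at $(x_k,x_k)$. Then
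\begin{equation}\label{parity}
\vt_{kl}\in\ZZ,\qquad\vt_k\in\tfrac12e_k+2\ZZ .
\end{equation}

\subsection{Winding around translates}

\begin{lemma}\label{translates}
Let $\ell$ be a subarc of $T$ with ends in $B$, closed by a straight segment.
Then $\wind(\ell,x+\gamma)=0$ for all $x\in T\cap B$ and $\gamma\in L-\{0\}$.
\end{lemma}

\begin{proof}
The loop $\ell$ lies in the convex hull $\conv(T)$, so its winding number
vanishes outside this hull. Since $w$ is a vertex of $K$, at least one of the
points $w+\gamma$ and $w-\gamma$ is not in $K$. It is then at distance $>3R$
from $K$.

If $w+\gamma\notin K$, the point $x+\gamma$ is at distance $>2R$ from $K$. So
it is outside $\conv(T)$, and we are done.

If $w-\gamma\notin K$, the arc $T+\gamma$ does not meet $B$. It does not meet
$T$ either, because $T$ embeds in $E$. So the winding number of $\ell$ is
constant along $T+\gamma$. This arc contains $x+\gamma$. It also contains a
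point outside $\conv(T)$, since a compact convex set cannot contain a
nontrivial translate of itself.
\end{proof}

Let $j$ be the index such that $w\in z_j+L$, and set $A=\ve c_j$. Let $\eta$ be
the sum of the coordinates of $\omega$ on $(f_1f_2)^{(j)}\mathbf v$ and
$(f_2f_1)^{(j)}\mathbf v$. By (\ref{fay}),
$$
\eta=\sigma_{\la_1}(t_1-z_j)\sigma_{\la_2}(t_2-z_j).
$$

\begin{corollary}\label{local}
There is a holomorphic function $U$ on $B\times B$, with $U(0,0)\ne0$, which
has the following property. Let $k\le l$, let $v_1$ lie on the $k$th hairpin,
and let $v_2$ lie after it on the $l$th one. Then
$$
\Theta^\ve\eta\,dt_1dt_2=p^{2a_k+2a_l}\,v_1^{A-1}v_2^{A-1}(v_2-v_1)^\ve\,
U(v_1,v_2)\,dv_1dv_2 .
$$
Here $\arg v_1$ and $\arg v_2$ vanish at $x_k$ and $x_l$, and $\arg(v_2-v_1)$
is the determination chosen above. The function $U$ does not depend on $k,l$.
\end{corollary}

\begin{proof}
The factors in one variable have the stated form, by (\ref{ak}) and because the
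functions $\sigma_{\la_a}(t-z_j)$ have simple poles at $w$. It remains to show
that a logarithm of $\theta(t_2-t_1)/(t_2-t_1)$ on $T\times T$ agrees, on
$(T\cap B)^2$, with a single logarithm on $B\times B$.

On a large disc, $\theta(u)/u$ is the product of a nonvanishing holomorphic
function and of finitely many factors $u-\gamma$, with $\gamma\in L-\{0\}$. For
such a $\gamma$, the function $t_2-t_1-\gamma$ has a logarithm on $T\times T$
and one on $B\times B$. Let $d(x,y)$ be their difference at
$(x,y)\in(T\cap B)^2$. If we change $y$, then $d$ changes by
$2\pi i\wind(\ell,x+\gamma)$, for a loop $\ell$ as in Lemma \ref{translates}.
If we change $x$, it changes by $2\pi i\wind(\ell',y-\gamma)$, for another such
loop. Both numbers vanish, so $d$ is constant.
\end{proof}

\section{A sum without cancellation}\label{sum}

The leading coefficient of $J_T$ will be a multiple of
\begin{equation}\label{P}
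P=\sum_{k}p^{4a_k+\vt_k}
+(p^{1/2}+p^{-1/2})\sum_{k<l}e_ke_l\,p^{2a_k+2a_l+\vt_{kl}} .
\end{equation}
To show that $P\ne0$, we need a topological lemma. The construction of $i'$ and
the inequality for $a_{i'}$ are taken from the proof of the Key Lemma of
\cite{Bi}.

\begin{lemma}\label{digon}
Let $k<l$ and $i\in\{k,l\}$. If $\vt_i<\vt_{kl}$, there is an index $i'$ such
that $a_{i'}>a_i$ and $\vt_{i'}>\vt_{kl}$.
\end{lemma}

\begin{proof}
Reversing the orientation of $T$ adds the same constant to all the numbers
$\vt$, and does not change the differences of the $a_i$. So we may assume that
$i=k$.

Lift the subarc of $T$ from $x_k$ to $x_l$ by the map $v=x_k+e^\zeta$. We get a
simple curve in the $\zeta$-plane. It comes from $\Ree\zeta=-\infty$, where it
is asymptotic to the line $\Imm\zeta=\pi\vt_k$. It ends at the right end of the
half-line
$$
D=\{\Imm\zeta=\pi\vt_{kl},\ \Ree\zeta\le\log|x_l-x_k|\},
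$$
which is a lift of the segment from $x_k$ to $x_l$. Stop the curve at the first
point where it meets $D$. This point projects to some $x_{i'}\ne x_k$. Follow
$D$ back to the left, and close the path by a vertical segment far to the left.

We obtain a simple closed curve. Since $\vt_k<\vt_{kl}$, its leftmost segment
is traversed downwards, so the curve is oriented counterclockwise. Let $\Omega$
be the region which it bounds. For $y\in Z$, the number $\wind(\ell_{ki'},y)$
is the number of preimages of $y$ in $\Omega$. These numbers are not all zero.
Otherwise $\Omega$ would give a contraction of $\ell_{ki'}$ in $\CC-Z$, contrary
to Lemma \ref{normal}, 3). Since the $c_j$ are positive, (\ref{ak}) gives
$a_{i'}>a_k$.

Let $\varphi$ be the total rotation of the tangent along the lifted subarc, up
to the point where we stopped it. From $dv=e^\zeta d\zeta$ we get
$\pi\vt_{i'}=\pi\vt_{kl}+\varphi$. The total rotation of the tangent of the
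closed curve is $2\pi$. The two corners on the left contribute $\pi$ in the
limit, and the corner on $D$ contributes $\pm\pi/2$. Hence $\varphi\ge\pi/2$.
\end{proof}

\begin{prop}\label{nonzero}
We have $P\ne0$.
\end{prop}

\begin{proof}
Let $M$ be the largest of the numbers $4a_k+\vt_k$. Let $k<l$ and
$i\in\{k,l\}$. We claim that
\begin{equation}\label{ineq}
4a_i+\vt_{kl}+\tfrac12\le M,\qquad
\text{with equality only if }\ \vt_i=\vt_{kl}+\tfrac12 .
\end{equation}
This is clear if $\vt_i\ge\vt_{kl}+\frac12$. Otherwise $\vt_i<\vt_{kl}$ by
(\ref{parity}). Lemma \ref{digon} and (\ref{parity}) then give
$$
4a_i+\vt_{kl}+\tfrac12<4a_{i'}+\vt_{i'}\le M,
$$
which proves the claim.

Take the mean of (\ref{ineq}) for $i=k$ and $i=l$. We find that
$2a_k+2a_l+\vt_{kl}+\frac12\le M$. If equality holds, then $\vt_k=\vt_l$, so
that $e_ke_l=1$. Thus all the exponents in (\ref{P}) are at most $M$, and every
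term of exponent $M$ has the sign $+$. There is at least one such term.

The exponents are rational; let $N$ be a common denominator. Then $P$ is the
value at $p^{1/N}$ of a nonzero Laurent polynomial with integer coefficients.
Since $p^{1/N}$ is transcendental, $P\ne0$.
\end{proof}

\begin{remark}\label{sl2}
We used the fact that the exponents of $\theta(t_2-t_1)$ and of the
$\theta(t_a-z_j)$ in $\Theta^\ve$ have positive ratios. For $\SL_2$ with two
integration variables, the first exponent is $2/\kappa$, and the zero weight
condition forces the others to add up to $-4/\kappa$ for each variable. So no
choice of weights gives positive ratios in that case.
\end{remark}

\section{Growth in the spectral parameter}\label{asymptotics}

\subsection{The local integrals}

Call {\em Hankel loop} a hairpin whose two radii have been prolonged to
infinity, oriented counterclockwise. Let us set
$$
F=e^{v_1+v_2}\,v_1^{A-1}v_2^{A-1}(v_2-v_1)^\ve\,dv_1dv_2 ,
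$$
with $\arg v_a=0$ on the positive half-line. Let $I$ be the integral of $F$ over
two disjoint Hankel loops, with $v_2$ on the outer one, and with
$\arg(v_2-v_1)=0$ when $v_1,v_2>0$.

Now let $v_1$ and $v_2$ lie on the same Hankel loop. Let $D_+$ and $D_-$ be the
integrals of $F$ over the pairs where $v_2$ comes after $v_1$, and before
$v_1$. We take $\arg(v_2-v_1)$ close to $\pm\pi/2$ when both points are near the
positive half-line. For $\Ree\ve\le-1$, the $D_\pm$ are defined by analytic
continuation.

\begin{lemma}\label{selberg}
We have
$$
D_\pm=\frac{p^{\pm1/2}}{p^{1/2}+p^{-1/2}}\,I,\qquad I\ne0 .
$$
\end{lemma}

\begin{proof}
We compute for $\Ree\ve>0$; the formulas extend by analytic continuation. Let
the two loops of $I$ merge. We get $I=D_++D_-$. Next put $v_2$ on the inner
loop, with $\arg(v_2-v_1)=\pi$ when $v_1,v_2>0$. By symmetry the integral is
$pI$, and merging the loops gives $pI=D_++p^2D_-$. These two equations give the
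first formula.

Now let the loop of $D_+$ collapse on the negative half-line. Set
$$
S=\int_{0<r<r'}e^{-r-r'}(rr')^{A-1}(r'-r)^\ve\,dr\,dr'
=\frac{\Gamma(A)\Gamma(A+\ve/2)\Gamma(\ve)}{\Gamma(\ve/2)} ;
$$
this is the Laguerre form of Selberg's integral (\cite{AAR}, sect.~8.2). The
pairs of incoming points contribute $e^{-2\pi iA}S$. The pairs of outgoing
points contribute $pe^{2\pi iA}S$, and the mixed pairs contribute $-(1+p)S$.
Therefore
$$
D_+=e^{-2\pi iA}(1-e^{2\pi iA})(1-pe^{2\pi iA})\,S .
$$
Since $A=\ve c_j$, with $c_j$ a positive rational and $\ve$ not rational, every
factor is finite and nonzero.
\end{proof}

\subsection{The growth formula}

\begin{thm}\label{growth}
Let $T$ be a contour and let $\xi\in\CC-\{0\}$. Assume that $\Ree(\xi t)$
reaches its maximum on $K(T)$ at a single point, which is not an end of $T$.
Then
$$
\lim_{s\to+\infty}\frac1s\log\|J_T(s\xi)\|=2h_T(\xi).
$$
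\end{thm}

\begin{proof}
We may assume that $|\xi|=1$, and use the notation of \ref{position}. Let $J(s)$
be the integral (\ref{J}) at $s\xi$, with $\omega$ replaced by $\eta$. It is the
sum of two coordinates of $J_T(s\xi)$. We will show that
\begin{equation}\label{limit}
\lim_{s\to+\infty}s^{2A+\ve}e^{-2s\xi w}J(s)
=\frac{U(0,0)\,I\,P}{p^{1/2}+p^{-1/2}} .
\end{equation}
The right side is nonzero by Cor.~\ref{local}, Prop.~\ref{nonzero} and Lemma
\ref{selberg}. Together with (\ref{upper2}), this will prove the theorem.

Let $\chi$ be a smooth function on $\CC$, supported in the interior of $B$ and
equal to $1$ for $|v|\le R/2$. Write $J=J'+J''$, where $J'$ is obtained by
inserting $\chi(v_1)\chi(v_2)$ in the integral. On the support of the integrand
of $J''$, we have $\Ree(v_1+v_2)\le-\delta/2$ by Lemma \ref{normal}, 2). The
singular factors are distributions of finite order, so
$e^{-2s\xi w}J''(s)=O(s^de^{-s\delta/2})$ for some $d$.

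By Cor.~\ref{local}, $e^{-2s\xi w}J'(s)$ is a sum of integrals over the pairs
$k\le l$ of hairpins. The integrands are singular only where $v_1=0$, $v_2=0$ or
$v_1=v_2$. So we may deform the hairpins inside $\{0<|v|<R/2\}$, keeping them
simple and disjoint. We shrink their curved parts by the factor $1/s$, and then
replace $v_a$ by $v_a/s$. This produces the factor $s^{-2A-\ve}$. What remains
is the integral of
$$
p^{2a_k+2a_l}\,\chi(v_1/s)\chi(v_2/s)\,U(v_1/s,v_2/s)\,F
$$
over fixed Hankel loops, oriented as the hairpins are. The factor in front of
$F$ has bounded derivatives of all orders, uniformly in $s\ge1$. It tends to
the constant $p^{2a_k+2a_l}U(0,0)$, with its derivatives, on compact sets.
Since $F$ decreases exponentially along the loops, we may pass to the limit.
This holds also for $k=l$, where the singularity on the diagonal is a
distribution of finite order.

For $k<l$, the orientations give the sign $e_ke_l$, and the determination of
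$(v_2-v_1)^\ve$ gives the factor $p^{\vt_{kl}}$. By the symmetry of $F$, it does
not matter which of the two loops is the outer one. The limit is therefore
$$
U(0,0)\,e_ke_l\,p^{2a_k+2a_l+\vt_{kl}}\,I .
$$
For $k=l$, the two orientation signs cancel. The domain is that of $D_+$ if
$e_k=1$, and that of $D_-$ if $e_k=-1$. The limit is then
$$
U(0,0)\,p^{4a_k+\vt_k\mp1/2}D_\pm
=U(0,0)\,\frac{p^{4a_k+\vt_k}}{p^{1/2}+p^{-1/2}}\,I .
$$
Adding these terms and comparing with (\ref{P}), we obtain (\ref{limit}).
\end{proof}

\section{Faithfulness of the monodromy}\label{monodromy}

\begin{prop}\label{straight}
Let $T$ be a contour which is a straight segment, and let $T'$ be a contour
with the same ends. Assume that $J_{T'}(\xi)=CJ_T(\xi)$ for all $\xi$, where $C$
does not depend on $\xi$. Then $T'$ is isotopic to $T$.
\end{prop}

\begin{proof}
We have $K(T)=T\subset K(T')$. Suppose that $K(T')\ne T$. Then $K(T')$ has a
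vertex $w\notin T$. Choose $\xi$ such that $\Ree(\xi t)$ reaches its maximum on
$K(T')$ only at $w$. By Thm.~\ref{growth} and (\ref{upper2}),
$$
H_{T'}(\xi)=2h_{T'}(\xi)>2h_T(\xi)\ge H_T(\xi),
$$
which contradicts the hypothesis.

So the taut path of $T'$ lies in $T$. After an isotopy, $T'$ lies in a thin
neighborhood of $T$. This neighborhood is a disc which embeds in $E$ and
contains only two points of $Z$. In such a disc, any two simple arcs joining the
two points are isotopic.
\end{proof}

We can now prove the main result.

\begin{thm}\label{faithful}
Let $\G$, $\beta$, $n$ and $c_1,\dots,c_n$ be as in section \ref{equations},
and let $e^{2\pi i/\kappa}$ be transcendental. Then the projective action of
$\Gamma_{1,n}$ on the solutions of the KZB system with values in $V[0]$ is
faithful. In particular, no nontrivial element of $\pi_1(\cZ)$ acts on the
solutions as a scalar.
\end{thm}

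\begin{proof}
We take a base point with $0<z_1<\dots<z_n<1$. Consider the straight contours
$$
[z_1,z_2],\ \dots,\ [z_{n-1},z_n],\quad[z_n,z_1+1],\quad[z_1,z_2+\tau].
$$
Their projections to $E$ have disjoint interiors and cut $E$ into a disc. By
the Alexander method (\cite{FM}, sect.~2.3), an element of $\Gamma_{1,n}$ which
fixes the isotopy class of each of these arcs is trivial.

Let $\phi\in\Gamma^0$ act on $\cS$ as a scalar, and let $T$ be one of these
contours. By (\ref{cont}), $J_{\phi(T)}$ is a constant multiple of $J_T$. By
Prop.~\ref{straight}, $\phi(T)$ is isotopic to $T$. Therefore $\phi=1$.

Now let $g\in\Gamma_{1,n}$ act as a scalar. For $T$ as above, let $\phi_T$ be
the Dehn twist along the boundary of a thin neighborhood of the projection of
$T$. It belongs to $\Gamma^0$. The commutator $g\phi_Tg^{-1}\phi_T^{-1}$ lies in
the normal subgroup $\Gamma^0$ and acts as a scalar, so it is trivial. Hence $g$
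fixes the isotopy class of the twisting curve (\cite{FM}, sect.~3.3). This curve
bounds a disc with two marked points on exactly one side, so $g$ fixes the
class of the arc. This holds for all our arcs, and so $g=1$.
\end{proof}

\begin{remark}
The $c_j$ may be taken to be arbitrary positive real numbers with sum $1$. The
proof of Prop.~\ref{nonzero} then shows that $P$ is a nonzero exponential sum
in $\ve$. There are countably many such sums. So Thm.~\ref{faithful} holds for
all $\kappa$ outside a countable set.
\end{remark}

\section{Rotation sets}\label{rotation}

Let $\phi\in\Gamma^0$. Let $f$ be a homeomorphism of $\CC$ which fixes $Z$ and
lifts a representative of $\phi$. The rotation set $\rho(f)$ is the set of
limits of sequences $(f^{k_i}(y_i)-y_i)/k_i$, with $y_i\in\CC$ and
$k_i\to\infty$. It is compact and convex (\cite{MZ}), and it contains $0$. Its
support function is
$$
h_\rho(\xi)=\lim_{k\to\infty}\frac{m_k(\xi)}k,\qquad
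m_k(\xi)=\max_{y\in\CC}\Ree\big(\xi(f^k(y)-y)\big).
$$
The use of pseudo-Anosov representatives in the study of these sets goes back
to \cite{LM}.

Let us call $\xi$ {\em generic} if $\Ree(\xi t)$ is injective on $Z$. This
excludes countably many directions. By (\ref{cont}), $H_{\phi^k(T)}$ is the
growth rate of the integral obtained by continuing $J_T$ along $\phi^k$.

\begin{thm}\label{rot}
For every contour $T$ and every generic $\xi$, we have
$$
\limsup_{k\to\infty}\frac1{2k}\max\big(H_{\phi^k(T)}(\xi),0\big)\le h_\rho(\xi).
$$
If $f$ lifts a map which is pseudo-Anosov relative to the marked points, then
the limit exists and is equal to $h_\rho(\xi)$.
\end{thm}

\begin{proof}
Apply (\ref{upper}) to smooth approximations of $f^k(T)$. We get
$H_{\phi^k(T)}(\xi)\le2m_k(\xi)+O(1)$, which is the first statement.

Assume now that the map is pseudo-Anosov. We will show that there is a constant
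$C$ such that, for all large $k$ and all $y\in\CC$,
\begin{equation}\label{shadow}
\operatorname{dist}\big(f^k(y)-y,\ K(\phi^k(T))\big)\le C .
\end{equation}
This gives $h_{\phi^k(T)}(\xi)\ge m_k(\xi)-C|\xi|$. If $h_\rho(\xi)=0$, there is
nothing more to prove. If $h_\rho(\xi)>0$, then for large $k$ the maximum of
$\Ree(\xi t)$ on $K(\phi^k(T))$ is not reached at the ends of the contour, which
are fixed. Thm.~\ref{growth} then applies and gives the result.

Let us prove (\ref{shadow}). We use the singular flat metric defined by the two
invariant foliations. A path of bounded length for this metric has bounded
Euclidean diameter in $\CC$. The completion $X'$ of the universal cover of
$\CC-Z$ for this metric is CAT(0). Fix a contour $T_0$. The geodesics of $T$ and
$T_0$ for this metric are unions of saddle connections, and these are transverse
to both foliations. Choose in them segments $b$ and $b_0$ which contain no
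singular or marked point.

The foliations are minimal. So there is $R_1$ with the following two
properties. Every regular stable segment of length $R_1$ meets a translate of
$b$. Every regular straight segment of length $R_1$, whose direction is close
enough to the unstable one, crosses a translate of $b_0$ transversally.

By continuity, we may assume that $y$ lies on a regular stable leaf. After
translating $y$ by an element of $L$, we find $y'\in b$ at stable distance at
most $R_1$ from $y$. Then $|y|$ and $|f^k(y)-f^k(y')|$ are bounded. For large
$k$, the segment $f^k(b)$ is long, and its direction is close to the unstable
one. So it crosses some $b_0+\gamma$, with $\gamma\in L$, at a bounded distance
from $f^k(y')$.

The segment $f^k(b)$ is part of the geodesic of $\phi^k(T)$. Lift this geodesic
and that of $T_0+\gamma$ to $X'$, through a common lift of the crossing. The
intersection of two geodesics of a CAT(0) space is connected, so the lifts meet
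only there. Hence their ends are distinct, and their intersection number is
odd. It follows that every contour isotopic to $\phi^k(T)$ meets $T_0+\gamma$.
Passing to the limit, so does the taut path of $\phi^k(T)$. Since $T_0+\gamma$
lies within a bounded distance of $f^k(y)$, and $|y|$ is bounded, (\ref{shadow})
follows.
\end{proof}

\end{document}
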